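# Regularity of perimeter minimizers in contact manifolds, and the Bernstein problem in the first Heisenberg group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimizers of the perimeter in contact sub-Riemannian manifolds, with no a priori regularity assumption. In dimension at least five, a minimizing boundary is a smooth noncharacteristic hypersurface outside a closed set of codimension at least two in the boundary. In every dimension, minimizers have locally finite Euclidean perimeter. In dimension three, minimizing boundaries are ruled. We also classify all entire minimizers in the first Heisenberg group.

## 1. Introduction

### Setting

The Heisenberg group $\mathbb H^n$ is $\mathbb R^n\times\mathbb R^n\times\mathbb R$ with the product
$$(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+x\cdot y').$$
Its left-invariant fields are $Z_{2i-1}=\partial_{x_i}$, $Z_{2i}=\partial_{y_i}+x_i\partial_t$ and $T=\partial_t$. We write $\delta_r(x,y,t)=(rx,ry,r^2t)$ and $Q=2n+2$. Balls $B_r(p)$ and Hausdorff dimension refer to the Carnot–Carathéodory distance $d$. A *vertical half-space* is a half-space invariant under translation in $t$.

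Let $A$ be a smooth field of invertible matrices on an open set $\Omega\subset\mathbb H^n$, and put $V_i=\sum_jA_{ij}Z_j$. We declare this frame orthonormal and identify horizontal vectors with their coordinates in it. We write $\nabla f=(V_if)_i$ for smooth $f$, and $Df$ for the distributional version. For $A=I$, the *standard* case, we also write $\nabla_H$ and $D_H$. The symbol $\partial$ denotes Euclidean derivatives, and divergences refer to Lebesgue measure.

A set $E$ is a *minimizer* in $\Omega$ if $D1_E$ is a Radon measure and
$$|D1_E|(U)\le |D1_{E'}|(U)\qquad\text{whenever }E\triangle E'\Subset U\Subset\Omega .$$
We write $D1_E=\nu\mu$ with $|\nu|=1$, and $\partial E=\operatorname{spt}\mu$.

By Darboux's theorem, the perimeter of any smooth contact sub-Riemannian manifold with a smooth volume is locally of this form; the volume density is absorbed into $A$. So Theorems A–C below hold in all such manifolds.

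### Results

**Theorem A (partial regularity).** *Let $n\ge2$ and let $E$ be a minimizer. There is a relatively closed set $\Sigma\subset\partial E$, disjoint from the reduced boundary, such that $\partial E\setminus\Sigma$ is a $C^\infty$ hypersurface without characteristic points. Each compact subset of $\Sigma$ can be covered by $Cr^{3-Q}$ balls of radius $r$, for all small $r$. In particular $\dim\Sigma\le Q-3$, while $\partial E$ has dimension $Q-1$.*

**Theorem B.** *For every $n\ge1$, minimizers have locally finite Euclidean perimeter.*

For $n=1$, put $v^\perp=(v_2,-v_1)$ and $b=(\operatorname{div}V_1,\operatorname{div}V_2)$. The characteristic curves of a smooth minimal surface with horizontal normal $v$ solve
$$\dot\gamma=v^\perp,\qquad \dot v=-(b(\gamma)\cdot v)\,v^\perp .\tag{1.1}$$
In $\mathbb H^1$ they are horizontal lines.

**Theorem C (ruling).** *Let $n=1$ and let $E$ be a minimizer. For $\mu$-a.e. $p$, the solution of (1.1) starting at $(p,\nu(p))$ satisfies $\gamma(s)\in\partial E$ for all $s$ near $0$, and $\nu(\gamma(s))=v(s)$ for a.e. such $s$.*

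For a non-affine convex function $\phi:\mathbb R^2\to\mathbb R$ with $|\nabla\phi|=1$ a.e., define the measure
$$\sigma_\phi=\int_0^\infty(\mathrm{id}+s\nabla\phi)_\#\mathcal L^2\,ds .$$

**Theorem D (Bernstein problem).** *For each such $\phi$, the measure $\sigma_\phi$ has a locally bounded density, and*
$$(x-u_y,\;u_x)=\sigma_\phi\nabla\phi\tag{1.2}$$
*has a locally Lipschitz solution $u:\mathbb R^2\to\mathbb R$, unique up to a constant. Up to null sets, the minimizers of the standard perimeter in all of $\mathbb H^1$ with nonempty boundary are exactly:*

- *the vertical half-spaces;*
- *the sets $\{t>u\}$ and $\{t<u\}$ with $u$ as above.*

*Only the vertical half-spaces have a continuous horizontal normal.*

For example, $\phi=\sqrt{x^2+y^2}$ gives the horizontal plane $t=xy/2$. The function $\phi=a|x|+cy$, with $a>0$ and $a^2+c^2=1$, gives the cone $t=cx|x|/(2a)$. These cones are singular and arbitrarily flat, so the flatness theorem behind Theorem A (Theorem 5.4) fails for $n=1$.

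I do not claim that the bound $Q-3$ is sharp. For the minimizer $\{t>0\}$, the set $\Sigma$ has dimension $n$.

### Previous results

*Higher dimensions.* For general minimizers in $\mathbb H^n$, the known results were intrinsic rectifiability [FSS], Lipschitz approximation [M1, MS] and a height estimate [MV]. Monti [M2] obtained a harmonic blow-up under a stronger notion of minimality. Smoothness was known for Euclidean Lipschitz graphs that are vanishing viscosity limits [CCM2]. To my knowledge, a general minimizer was not known to have a single smooth boundary point.

*Dimension three.* Capogna, Citti and Manfredini [CCM1] in $\mathbb H^1$, and Barbieri and Citti [BC] in general structures, proved that Euclidean Lipschitz vanishing viscosity graphs are foliated by characteristic curves. Other results cover stationary surfaces of class $C^1$ [CHY, GR], Euclidean Lipschitz surfaces [G], and certain Sobolev graphs [NSV]. All of them assume Euclidean regularity.

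*The Bernstein problem.* Rigidity of stable surfaces in $\mathbb H^1$ is known under $C^2$ [BSV, DGNP, HRR], Euclidean Lipschitz [NS, GiR] and Sobolev [NSV] hypotheses. Nonsmooth entire minimizers were found in [MSV, R]. Young [Y2] proved that an entire minimizing intrinsic graph ruled by complete lines is a plane.

Theorem D answers two open questions:

- Young [Y1] asked whether a nonplanar entire minimizing intrinsic Lipschitz graph must be a $t$-graph. It must.
- Nicolussi Golo, Serra Cassano and Vedovato [NSV] asked whether an entire minimizing graph of intrinsic class $C^1$ must be ruled by lines. It is in fact a vertical plane.

For $n\ge2$ there are smooth nonplanar entire minimizing intrinsic graphs [GV].

### Methods

The main tool is an average of contact deformations of $E$. This gives a smooth function that minimizes the total variation up to a quadratic error. Comparison with localized translates is familiar in Euclidean problems [F, CSV], and the codimension-two bound is analogous to [ASS]. Contact variations, and a version for smooth surfaces of identity (3.1) with $\beta=\arctan$, appear in the work of Chen, Kao and Lien on isoperimetry [CKL].

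Section 5 combines De Giorgi's truncations, improvement of flatness by compactness [S], and iteration with polynomials [DS]. Its competitors are obtained only by cutting $E$ with smooth graphs. This avoids interpolating between rough intrinsic graphs, which need not preserve finite perimeter.

### Standard facts

**(F1)** Bounded sets of $BV_H$ are precompact in $L^1_{\rm loc}$, and the coarea formula holds [GN]. By the latter, if $E$ is a minimizer then $f=1_E$ has *least gradient*: $|Df|(U)\le|Df'|(U)$ whenever $f-f'$ has compact support in $U\Subset\Omega$.

**(F2)** Minimizers are locally quasiminimizers of the standard perimeter. Hence, by [KKLS], for $p\in\partial E$ and small $r$, locally uniformly,
$$\min(|B_r(p)\cap E|,|B_r(p)\setminus E|)\ge cr^Q,\qquad cr^{Q-1}\le\mu(B_r(p))\le Cr^{Q-1}.$$
For entire standard minimizers this holds for all $r$, with uniform constants.

**(F3)** A nontrivial subset of $\mathbb H^n$ whose standard horizontal normal is constant is a vertical half-space [FSS, proof of the blow-up theorem].

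## 2. Averaging contact deformations

Let $f\in L^\infty(\mathbb H^n)$ be nonconstant, have least gradient in $\Omega$, and satisfy $\sup_p|D_Hf|(B_1(p))<\infty$. For a local minimizer $E$, we take $1_E$ times a cutoff and shrink $\Omega$. Write $D_Hf=\nu_0\mu_0$ and, in $\Omega$, $Df=\nu\mu$. Fix an open set $U\Subset\Omega$. Constants may depend on $f$ and $U$, but not on $h\in(0,1)$.

Consider the probability density
$$\rho_h(g)=c\,h^{-2n-1}\big(1+|g|^2/h^2\big)^{-2n-1},$$
where $|g|$ is the Euclidean norm. It satisfies $\int|g|^2\rho_h\le Ch^2$ and $|\partial^j\rho_h|\le C_j(h+|g|)^{-j}\rho_h$.

Put $K(p,q)=\rho_h(pq^{-1})$. Right-invariant fields have affine coefficients and commute with $p\mapsto pq^{-1}$. Therefore
$$|\partial_p^jK(p,q)|\le C_jh^{-j}K(p,q)\qquad(p\in U,\ q\in\mathbb H^n).\tag{2.1}$$

Let $f_g(p)=f(g^{-1}p)$. On $U$ define
$$F=\int\rho_h(g)f_g\,dg,\qquad m\,dp=\int\rho_h(g)|Df_g|\,dg,\qquad \bar\nu=\frac{\nabla F}{m},\qquad e=1-|\bar\nu|^2 .$$
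Set $k(p,q)=K(p,q)|A(p)\nu_0(q)|$ and $v(p,q)=A(p)\nu_0(q)/|A(p)\nu_0(q)|$. Left invariance of the $Z_j$ gives
$$m=\int k\,d\mu_0(q),\qquad m\bar\nu=\int kv\,d\mu_0(q),\qquad me=\int k|v-\bar\nu|^2\,d\mu_0(q).\tag{2.2}$$
So these functions are smooth, $m>0$ and $|\bar\nu|\le1$.

**Lemma 2.1.**

(a) *For every $\eta\in C_c^\infty(U)$, $\ \int_Um\le\int_U|\nabla(F+\eta)|+Ch^2$.*

(b) *We have $|\partial m|\le Cm/h$, $\ |\partial\bar\nu|\le C(1+\sqrt e/h)$, and*
$$\int_Ume\le Ch^2,\qquad \int_Um\,(1+|\partial\bar\nu|^2)\le C.$$

(c) *As $h\to0$, $F\to f$ in $L^1(U)$ and $(\mathrm{id},\bar\nu)_\#(m\,dp)\rightharpoonup(\mathrm{id},\nu)_\#\mu$.*

*Proof.* (a) The contact vector fields are the fields
$$\Xi_\psi=\psi T+\sum_i\big((Z_{2i}\psi)Z_{2i-1}-(Z_{2i-1}\psi)Z_{2i}\big).$$
Left translation by $g$ is the time-one flow of a right-invariant field. This field is contact, so it equals $\Xi_{\psi_g}$ with $\psi_g$ depending smoothly on $g$.

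Choose $U\Subset U'\Subset\Omega$ and $\chi\in C_c^\infty(U')$ equal to $1$ near $\overline U$. Let $\Phi_g$ be the time-one flow of $\Xi_{\chi\psi_g}$, and put $\tilde f_g=f\circ\Phi_g^{-1}$. There is $g_0>0$ such that $\tilde f_g=f_g$ on $U$ for $|g|\le g_0$.

Since $\Phi_g$ preserves the horizontal distribution, the chain rule gives
$$|D\tilde f_g|(U')=\int_{U'}|M_g\nu|\,d\mu ,$$
where $M_g(q)$ is an invertible matrix, smooth in $(g,q)$, with $M_0=I$. This is a smooth function of $g$ with a minimum at $0$. It is therefore at most $(1+C|g|^2)\mu(U')$, with $C$ independent of $f$.

For a probability measure $\omega$ on $\{|g|\le g_0\}$, put $\tilde F=\int\tilde f_g\,d\omega$ and $\tilde m=\int|D\tilde f_g|\,d\omega$. If $\eta\in BV_H$ has compact support in $U$, least gradient gives
$$\mu(U')\le|D(\tilde F+\eta)|(U)+\tilde m(U'\setminus U).$$
Combining this with the upper bound for $\tilde m(U')$, we get
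$$\tilde m(U)\le|D(\tilde F+\eta)|(U)+C\mu(U')\int|g|^2d\omega .\tag{2.3}$$
Take for $\omega$ the measure $\rho_h\,dg$ with its mass outside $\{|g|\le g_0\}$ moved to $0$. That mass is $O(h^2)$, and $|Df_g|(U)$ is bounded uniformly in $g$. This proves (a).

(b) Clearly $\int_Um\le C$. Taking $\eta=0$ in (a) gives $\int_Ume\le2\int_Um(1-|\bar\nu|)\le Ch^2$. By (2.1), $|\partial_pk|\le Ck/h$, which bounds $\partial m$. Differentiating (2.2) gives
$$m\,\partial\bar\nu=\int(\partial_pk)(v-\bar\nu)\,d\mu_0+\int k\,\partial_pv\,d\mu_0 .\tag{2.4}$$
Since $|\partial_pv|\le C$, Cauchy–Schwarz yields $|\partial\bar\nu|\le C(1+\sqrt e/h)$. The last bound follows.

(c) We have $F\to f$ and $m\,dp\rightharpoonup\mu$, and hence $m\bar\nu\,dp\rightharpoonup\nu\mu$. So any limit of the lifted measures disintegrates over $\mu$ into probability measures on the closed unit ball with barycenter $\nu$. As $|\nu|=1$, these are Dirac masses. ∎

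**Proof of Theorem B for $n\ge2$.** Write $\nabla_HF=m\zeta$ with $\zeta=A^{-1}\bar\nu$. Let $J$ be the complex structure with $Je_{2i-1}=e_{2i}$. Given $p$, choose a unit vector $a$ such that $a$ and $Ja$ are orthogonal to $\zeta(p)$. With $Z_a=\sum a_jZ_j$, we have
$$TF=[Z_a,Z_{Ja}]F=Z_a(m\,Ja\cdot\zeta)-Z_{Ja}(m\,a\cdot\zeta).$$
The terms containing derivatives of $m$ vanish at $p$. Hence $|TF|\le Cm(1+|\partial\bar\nu|)$, which is bounded in $L^1(U)$. So $T1_E$ is a measure. ∎

## 3. Dimension three

Let $n=1$, $\tau=\nu^\perp$ and $\bar\tau=\bar\nu^\perp$. The smooth field $S=[V_1,V_2]+b_1V_2-b_2V_1$ is transverse to the horizontal distribution, and
$$\bar\tau F=0,\qquad \operatorname{div}(m\bar\tau)=SF .$$
Put $\alpha=SF/m$. Then $\bar\tau m=m(\alpha-\operatorname{div}\bar\tau)$ and $\bar\tau(SF)=[\bar\tau,S]F$. Consequently, for any smooth function $\beta=\beta(\alpha)$,
$$\operatorname{div}(\beta m\bar\tau)=m(\alpha\beta-\alpha^2\beta')+m\alpha\beta'\operatorname{div}\bar\tau+\beta'\,[\bar\tau,S]F .\tag{3.1}$$

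**Proof of Theorem B for $n=1$.** Expanding the bracket in the frame $V_1,V_2,S$ gives
$$|[\bar\tau,S]F|\le Cm(1+|\alpha|+|\partial\bar\nu|).$$
Take $\beta=\arctan$. Then $\alpha\beta-\alpha^2\beta'\ge|\alpha|-C$, while $\beta'$ and $\alpha\beta'$ are bounded. Testing (3.1) with a cutoff $0\le\chi\in C_c^\infty(U)$ gives
$$\int\chi|SF|=\int\chi\,m|\alpha|\le C\int_Um(1+|\partial\bar\nu|)\le C.\tag{3.2}$$
So $S1_E$ is a measure. ∎

**Proof of Theorem C.** *Step 1: the mean curvature $\kappa=\operatorname{div}\bar\nu$ tends weakly to zero.* Let $G(p,v)$ be smooth, with compact support in $p\in U$, and write $G=G(p,\bar\nu(p))$. We claim that
$$\int mG\kappa=O(h^{1/2}).\tag{3.3}$$

For $w\in\mathbb R^2$ we have
$$|\bar\nu+w|^2=(1+\bar\nu\cdot w)^2+(\bar\tau\cdot w)^2-e(1-|w|^2).$$
So $|\bar\nu+w|\le1+\bar\nu\cdot w+(\bar\tau\cdot w)^2$ if $|w|\le\frac12$.

Apply Lemma 2.1(a) with $\eta=s\,mG$ and $s=\pm h^{3/2}$. Then $w=\nabla\eta/m=O(h^{1/2})$, and we obtain
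$$0\le Ch^2-s\int mG\kappa+s^2\int\frac{|\bar\tau(mG)|^2}{m}.$$
The last integrand is at most $Cm(1+\alpha^2+|\partial\bar\nu|^2)$. Since $m\alpha=\operatorname{div}(m\bar\tau)$, Lemma 2.1(b) gives $|\alpha|\le C/h$. By (3.2), the last integral is then at most $C/h$. This proves (3.3).

Also, integration by parts and Lemma 2.1(b) give
$$\Big|\int mG\,V_ie\Big|\le\frac Ch\int_Ume\le Ch.\tag{3.4}$$

*Step 2: a transport equation.* Using $\kappa=V_1\bar\nu_1+V_2\bar\nu_2+b\cdot\bar\nu$, one checks componentwise that
$$\bar\tau(\bar\nu)=(\kappa-b\cdot\bar\nu)\,\bar\nu^\perp+\tfrac12(\nabla e)^\perp .$$
Let $\mathcal G=v_2V_1-v_1V_2-(b\cdot v)\,v^\perp\!\cdot\partial_v$ be the generator of (1.1). For a test function $\varphi(p,v)$, estimates (3.3) and (3.4) give
$$\int m\,(\mathcal G\varphi)(p,\bar\nu)=\int m\,\bar\tau\big[\varphi(p,\bar\nu)\big]+o(1)=-\int\varphi(p,\bar\nu)\,SF+o(1).$$
By (3.2), the measures $(\mathrm{id},\bar\nu)_\#(SF\,dp)$ subconverge to a Radon measure $\lambda$. With $\tilde\mu=(\mathrm{id},\nu)_\#\mu$, Lemma 2.1(c) yields
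$$\int\mathcal G\varphi\,d\tilde\mu=-\int\varphi\,d\lambda .\tag{3.5}$$
This identity determines $\lambda$ and shows that it lives on $\Omega\times S^1$. Its projection to $\Omega$ is $S1_E$.

*Step 3: disintegration.* In a flow box with coordinates $(\ell,s)$ and $\mathcal G=\partial_s$, equation (3.5) reads $\partial_s\tilde\mu=\lambda$. Disintegrate both measures over a measure $\Pi$ equivalent to the projection of $\tilde\mu+|\lambda|$ to the $\ell$ variable. Testing with product functions gives $\partial_s\tilde\mu_\ell=\lambda_\ell$ for a.e. $\ell$. Thus
$$\tilde\mu=\int\theta_\ell(s)\,ds\;d\Pi(\ell),\qquad \theta_\ell\in BV_{\rm loc},\qquad\theta_\ell'=\lambda_\ell .\tag{3.6}$$
For $\tilde\mu$-a.e. $(\ell,s)$, the function $\theta_\ell$ is continuous and positive at $s$, hence positive on an interval around $s$. Since $\tilde\mu$ is concentrated on the graph of $\nu$ over the closed set $\partial E$, the theorem follows. ∎

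## 4. Entire minimizers in $\mathbb H^1$

In this section $A=I$, so $S=T$ and $b=0$. Write $z=(x,y)=\pi(p)$. The section $\{z\cdot v^\perp=0\}$ makes all of $\mathbb H^1\times S^1$ a flow box. Hence (3.6) holds globally, with $\ell$ ranging over oriented horizontal lines.

### Planar preliminaries

A 1-Lipschitz function $\phi$ on $\mathbb R^2$ has *slope one* on the oriented segment $[a,a']$ if $\phi(a')-\phi(a)=|a'-a|$. In that case
$$\phi(a')-|z-a'|\le\phi(z)\le\phi(a)+|z-a|\qquad\text{for all }z.$$
This has three consequences.

- At interior points of the segment, $\phi$ is differentiable and $\nabla\phi$ is the direction of the segment.
- Slope one on a forward ray $z_0+[0,\infty)v$ implies $\phi(z)\ge\phi(z_0)+v\cdot(z-z_0)$ for all $z$. A backward ray $z_0+(-\infty,0]v$ gives the opposite inequality.
- Slope one on a whole line implies that $\phi$ is affine.

**Lemma 4.1.** *Let $\phi$ be 1-Lipschitz and not affine. Let $\mathcal R$ be the set of differentiability points $z$ such that $\phi$ has slope one on the forward ray from $z$ with unit direction $\nabla\phi(z)$. Then $\int_0^\infty(\mathrm{id}+s\nabla\phi)_\#(1_{\mathcal R}\mathcal L^2)\,ds$ has a locally bounded density.*

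*Proof.* The affine lower bounds give $(\nabla\phi(z)-\nabla\phi(z'))\cdot(z-z')\ge0$ on $\mathcal R$. So $\mathrm{id}+s\nabla\phi$ does not decrease distances on $\mathcal R$, and each push-forward has density at most $1$. For large $s$ the image misses any given bounded set. Otherwise a limit of rays would be a whole line of slope one. ∎

### Proof of Theorem D

Let $E$ be an entire minimizer with nonempty boundary that is not a vertical half-space. By (F3), $\tau$ is not $\mu$-a.e. constant.

**Step 1: vertical averages have least gradient.** Let $E_s$ and $\mu_s$ be the translates of $E$ and $\mu$ by $s$ in the $t$ variable. For a finite positive measure $\omega$ on $\mathbb R$, put $f_\omega=\int1_{E_s}d\omega$ and $\mu_\omega=\int\mu_s\,d\omega$. We claim that
$$\mu_\omega(U)\le|D(f_\omega+\eta)|(U)\tag{4.1}$$
for all bounded open $U$ and all $\eta\in BV_H$ with compact support in $U$.

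If $\omega$ is a compactly supported probability measure, apply (2.3) to $\delta_{1/R}E$ in $B_1\Subset B_2$, with $g=(0,0,s/R^2)$. After scaling back, the error is at most $C\mu(B_{2R})R^{-4}\le C/R$. Since $|Df_\omega|\le\mu_\omega$, the resulting inequality on $B_R$ restricts to $U$. Let $R\to\infty$. General $\omega$ follow by truncation and (F2).

In particular $|Df_\omega|=\mu_\omega$, and $f_\omega$ has least gradient.

**Step 2: a potential.** *There is a 1-Lipschitz function $\phi$ that, for $\Pi$-a.e. $\ell$, has slope one on the projection of every interval on which $\theta_\ell>0$.*

Fix $\zeta\in C_c^\infty(\mathbb H^1)$ with $0\le\zeta\le1$, and a compactly supported $\psi\in BV(\mathbb R^2)$. Apply (4.1) with $\omega=ds|_{[-L,L]}$, $\eta=\psi(z)1_{\{|t|<L\}}$ and $U$ large. Split $\nu\mu=\zeta\nu\mu+(1-\zeta)\nu\mu$. By the triangle inequality, the second part can be cancelled from both sides.

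Up to measures of mass bounded independently of $L$, the integral of the translates of $\zeta\nu\mu$ is $\pi_\#(\zeta\nu\mu)\otimes dt|_{[-L,L]}$, and $D\eta$ is $D\psi\otimes dt|_{[-L,L]}$. Dividing by $2L$ and letting $L\to\infty$ gives
$$\int\zeta\,d\mu\le\big|\pi_\#(\zeta\nu\mu)+D\psi\big|(\mathbb R^2).$$

Every compactly supported divergence-free vector measure in the plane has the form $(D\psi)^\perp$. So every compactly supported vector measure with the same divergence as $\mathbf j=\pi_\#(\zeta\tau\mu)$ has mass at least $\int\zeta\,d\mu$. Since $\operatorname{div}(\tau\mu)=T1_E$, Theorem B shows that $\operatorname{div}\mathbf j$ is a finite measure. Kantorovich duality now provides a 1-Lipschitz $\phi_\zeta$ with
$$\int\zeta\,d\mu\le-\int\phi_\zeta\,d(\operatorname{div}\mathbf j)=\iint\zeta(\ell(s))\,(\phi_\zeta\circ\pi\circ\ell)'(s)\,\theta_\ell(s)\,ds\,d\Pi .$$
The equality follows from (3.6) by mollifying $\phi_\zeta$. Hence the derivative equals $1$ a.e. where $\zeta\theta_\ell>0$. Take $\zeta_j=1$ on $B_j$, normalize $\phi_{\zeta_j}(0)=0$, and let $\phi$ be a locally uniform limit of a subsequence. This proves the claim.

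It follows that, for $\mu$-a.e. $p$, the function $\phi$ is differentiable at $\pi(p)$ and
$$\tau(p)=\nabla\phi(\pi(p)).\tag{4.2}$$
In particular $\phi$ is not affine. We use (4.2) to define $\tau$ also $\mu_\omega$-a.e. Then $(Df_\omega)^\perp=\tau\mu_\omega$ and $\operatorname{div}(\tau\mu_\omega)=Tf_\omega$.

**Step 3: a splitting.** Let $\omega=\frac1{2r}e^{-|s|/r}ds$ with $r>0$. *There are positive measures $\mu^\pm$ such that*
$$\mu_\omega=\mu^++\mu^-,\qquad\operatorname{div}(\tau\mu^+)\ge0,\qquad\operatorname{div}(\tau\mu^-)\le0 .$$

Apply Section 2 to $f=f_\omega$. The formulas (2.2) can be written as integrals against $\mu$, with $K$ replaced by its convolution $\tilde K$ with $\omega$ in the $t$ variable. Since $|T\tilde K|\le\tilde K/r$, formula (2.4) gives $|T\bar\nu|\le\sqrt e/r$. Thus, on bounded sets,
$$\int|[\bar\tau,T]F|\le\int m|T\bar\nu|=O(h).$$

Given $\delta\in(0,1)$, choose a smooth logarithmic cutoff $\beta:\mathbb R\to[0,1]$ with $\beta=0$ on $(-\infty,0]$, $\beta=1$ on $[\delta,\infty)$ and $|\alpha\beta'(\alpha)|\le\delta$. By (3.1) and Lemma 2.1(b),
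$$\limsup_{h\to0}\|\operatorname{div}(\beta m\bar\tau)-m\alpha_+\|_{L^1(U)}\le C_U\,\delta .$$
The same bound holds for $\operatorname{div}((1-\beta)m\bar\tau)+m\alpha_-$.

Let $\mu^+$ and $\mu^-$ be subsequential limits of $\beta m\,dp$ and $(1-\beta)m\,dp$, first as $h\to0$ and then as $\delta\to0$. By Lemma 2.1(c), the limits of their lifts by $(\mathrm{id},\bar\tau)$ are dominated by $(\mathrm{id},\tau)_\#\mu_\omega$. So $\beta m\bar\tau\rightharpoonup\tau\mu^+$ and $(1-\beta)m\bar\tau\rightharpoonup\tau\mu^-$, which proves the claim.

**Step 4: $E$ is monotone in $t$.** Let $p_0\in\operatorname{spt}\mu^+$ and $z_0=\pi(p_0)$. We claim that
$$\max_{|z-z_0|\le R}\phi=\phi(z_0)+R\qquad\text{for every }R>0 .$$
If this fails for some $R$, there are $c\in(0,1)$ and $\delta>0$ such that
$$\psi=\phi\circ\pi-\phi(z_0)+\delta-c\,d(p_0,\cdot)$$
is negative on $\partial B_R(p_0)$. Define $\psi_\varepsilon$ by mollifying $\phi$ in the plane and $d(p_0,\cdot)$ by averaging left translates. Both gradients remain bounded by $1$, and $\nabla\phi_\varepsilon\circ\pi\to\tau$ holds $\mu^+$-a.e. by (4.2).

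Test $\operatorname{div}(\tau\mu^+)\ge0$ with the compactly supported $C^1$ function $(\psi_\varepsilon)_+^2\,1_{B_R(p_0)}$. This gives
$$0\ge\int_{B_R(p_0)}(\psi_\varepsilon)_+(\tau\cdot\nabla\phi_\varepsilon-c)\,d\mu^+\longrightarrow(1-c)\int_{B_R(p_0)}\psi_+\,d\mu^+>0,$$
a contradiction.

So for $\mu^+$-a.e. $p$, the function $\phi$ has slope one on a forward ray of direction $\tau(p)$. It therefore lies above an affine function with gradient $\tau(p)$. Likewise, for $\mu^-$-a.e. $p'$, it lies below an affine function with gradient $\tau(p')$. This forces $\tau(p)=\tau(p')$.

If both measures were nonzero, $\tau$ would be constant. Hence one of them vanishes, and $Tf_\omega$ has a sign. Letting $r\to0$ shows that $T1_E$ has a sign. Replacing $E$ by its complement if necessary, we have
$$E=\{t>u(z)\},\qquad u:\mathbb R^2\to[-\infty,\infty].$$

**Step 5: identification of $u$.** For $f=1_E$ we now have $TF\ge0$. So $\lambda\ge0$, and $\theta_\ell$ is nondecreasing. Since $\phi$ is not affine, Step 2 shows that $\theta_\ell$ vanishes near $-\infty$. Thus $\theta_\ell(s)=\lambda_\ell((-\infty,s))$.

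This says that $\mu$ is the integral, against $\lambda$, of arclength on forward horizontal rays, and that $\phi$ has slope one on their projections. The projected starting points are distributed as $\pi_\#(T1_E)=1_{\{|u|<\infty\}}\mathcal L^2$. At a starting point where $\phi$ is differentiable, the direction must be $\nabla\phi$. Hence $\{|u|<\infty\}\subset\mathcal R$ up to a null set, and
$$\sigma:=\pi_\#\mu=\int_0^\infty(\mathrm{id}+s\nabla\phi)_\#\big(1_{\{|u|<\infty\}}\mathcal L^2\big)\,ds .$$
By Lemma 4.1, $\sigma$ has a locally bounded density.

Let $\Gamma$ be smooth, with $\Gamma'$ compactly supported and $0\le\Gamma'\le1$. Then $\Gamma(u)=\mathrm{const}-\int1_E\,\Gamma'(t)\,dt$, so
$$\partial_x\Gamma(u)=-\pi_\#(\Gamma'\nu_1\mu),\qquad\partial_y\Gamma(u)=\pi_\#\big(\Gamma'(x\,T1_E-\nu_2\mu)\big).$$
These are locally bounded, uniformly in $\Gamma$. Since $E$ is nontrivial, $u$ is finite and locally Lipschitz.

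Thus $\mathcal R$ has full measure, and $\phi$ has a supporting affine function of unit slope at a.e. point. So $\phi$ is convex, $|\nabla\phi|=1$ a.e., and $\sigma=\sigma_\phi$. Letting $\Gamma'\uparrow1$ and using (4.2) gives (1.2).

**Step 6: the converse.** Let $\phi$ be convex and non-affine, with $|\nabla\phi|=1$ a.e. By convexity $\mathcal R$ has full measure, so $\sigma_\phi$ is locally bounded. Since $\nabla\phi$ is constant on each ray, for $\eta\in C_c^\infty(\mathbb R^2)$ we have
$$\int\nabla\eta\cdot\nabla\phi\,d\sigma_\phi=\iint_0^\infty\frac{d}{ds}\eta(z+s\nabla\phi(z))\,ds\,dz=-\int\eta .$$
Hence $\sigma_\phi\nabla\phi-(x,0)$ is divergence-free, and (1.2) has a locally Lipschitz solution, unique up to a constant.

The set $E=\{t>u\}$ satisfies $\pi_\#\mu=\sigma_\phi$ and $\tau=\nabla\phi$. Let $\phi_\varepsilon$ be mollifications of $\phi$. The horizontal fields $\xi_\varepsilon=(-\partial_y\phi_\varepsilon,\partial_x\phi_\varepsilon)$ are divergence-free, bounded by $1$, and converge to $\nu$ $\mu$-a.e. So, if $E\triangle E'\Subset U$,
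$$\mu(U)=\lim\int_U\xi_\varepsilon\cdot D1_E=\lim\int_U\xi_\varepsilon\cdot D1_{E'}\le|D1_{E'}|(U).$$
Thus $E$ and its complement are minimizers. Vertical half-spaces are calibrated in the same way by constant fields.

Finally, suppose that $\tau$ is continuous on such a graph, and view it as a function on $\mathbb R^2$. For a.e. $z$, we have $\tau=\nabla\phi(z)$ at a.e. point of the ray from $z$, and hence at $z$. So $\phi\in C^1$ and $|\nabla\phi|\equiv1$. A maximal integral curve of $\nabla\phi$ is then a whole line of slope one, a contradiction. ∎

## 5. Flatness implies smoothness for $n\ge2$

Write $p=(x,w)$, where now $x=x_1$ and $w=(y,z,t)$, with $y=y_1$ and $z\in\mathbb R^{2n-2}$. Put
$$\|w\|=\max(|y|,|z|,|t|^{1/2}),\qquad W_r=\{\|w\|<r\},\qquad C_r=(-r,r)\times W_r .$$
Let $L_2=\partial_y$ and $L_j=Z_j$ for $j\ge3$. Fix an invertible matrix $A^0$, on which constants may depend.

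We say that $E$ is *$\varepsilon$-close to $P$ over $W_r$* if, inside $(-1,1)\times W_r$ and up to null sets,
$$\{x<P(w)-\varepsilon\}\subset E\subset\{x<P(w)+\varepsilon\}.$$

For smooth $\psi(w)$, put $\xi_\psi=\nabla(x-\psi)/|\nabla(x-\psi)|$. With $\mathcal N(p,\zeta)=|A(p)\zeta|$, define
$$\mathcal H[\psi]=-\operatorname{div}\xi_\psi=\sum_{i,j}\mathcal N_{\zeta_i\zeta_j}Z_jZ_i\psi-\sum_j(Z_j\mathcal N_{\zeta_j}).$$
Here the derivatives of $\mathcal N$ are evaluated at $(p,e_1-\nabla_H\psi)$, and the last $Z_j$ acts on the $p$ variable only. Let $H[\psi](w)=\mathcal H[\psi](\psi(w),w)$.

The Hessian $(a_{ij})$ of $|A^0\zeta|$ at $e_1$ is nonnegative with kernel $\mathbb Re_1$. So the linearization of $H$ at $\psi=0$, $A=A^0$ is
$$\Delta=\sum_{i,j\ge2}a_{ij}L_iL_j ,$$
with a positive definite coefficient matrix. Since $[L_3,L_4]=T$, Hörmander's theorem shows that bounded solutions of $\Delta v=0$ are smooth, with interior estimates.

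When $A\equiv A^0$, the function $\mathcal H[0]$ vanishes identically. Suppose that $\|\varphi\|_{C^{k+2}}\le M$ and $\|A-A^0\|_{C^{k+2}}+\|P\|_{C^{k+2}}+\varepsilon\le\delta$, with $\delta$ small. Differentiating the formula for $\mathcal H$ in $\varepsilon$ and in $x$ gives
$$\|H[P+\varepsilon\varphi]-H[P]-\varepsilon\Delta\varphi\|_{C^k}\le C_{M,k}\,\delta\varepsilon,\qquad|\partial_x\mathcal H[P+\varepsilon\varphi]|\le C_M\delta.\tag{5.1}$$

We will use the stretched coordinate $s=(x-P(w))/\varepsilon$ and the horizontal fields
$$\tilde Z_1=\varepsilon\partial_x,\qquad\tilde Z_j=Z_j+(Z_jP)\partial_x\quad(j\ge2).$$
In the coordinates $(s,w)$ they are $\partial_s$, $\ \partial_y+(P+\varepsilon s)\partial_t$, and $L_3,\dots,L_{2n}$. Let $\mathcal V(f)$ be the sum of the total variations of the $\tilde Z_jf$, computed with respect to $ds\,dw$.

**Lemma 5.1.** *Let $\mathcal K\subset\mathbb R\times W_1$ be compact, and let $\|P\|_{C^1},\varepsilon\le1$. For integrable $f$ supported in $\mathcal K$, $a\in\mathbb R^{2n+1}$ and $G\subset\mathcal K$,*
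$$\|f(\cdot+a)-f\|_{L^1}\le C_{\mathcal K}|a|^{1/2}\mathcal V(f),\qquad|G|^{1-\iota}\le C_{\mathcal K}\mathcal V(1_G),\qquad\iota=\tfrac1{4n+2}.$$

*Proof.* The fields have bounded divergence, so composition with their flows for a small time $r$ changes $f$ by at most $Cr\mathcal V(f)$ in $L^1$. The commutator of the flows of $L_3$ and $L_4$ is a translation in $t$. So translation by $r$ in $t$ changes $f$ by at most $Cr^{1/2}\mathcal V(f)$.

Let $f_r$ be the average of the $t$-translates of $f$ over $[0,r]$. Then
$$\|f-f_r\|_{L^1}+r\|\partial_tf_r\|_{L^1}\le Cr^{1/2}\mathcal V(f).$$
Translation by $r$ in any other coordinate differs from the corresponding flow by a displacement in $t$ of size $O(r)$. Comparing the two on $f_r$ proves the first inequality for small $a$. The triangle inequality and the compact support extend it to all $a$.

Since $\int|G\cap(G+a)|\,da=|G|^2$, some $a$ with $|a|\le C|G|^{1/(2n+1)}$ satisfies $|G\cap(G+a)|\le|G|/2$. The second inequality now follows from the first. ∎

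**Proposition 5.2 (harmonic approximation).** *For each $\sigma>0$ there is $\delta_1>0$ with the following property. Let $E$ be a minimizer in $C_1$ that is $\varepsilon$-close to a smooth $P$ over $W_1$, and suppose that*
$$\|A-A^0\|_{C^2}+\|P\|_{C^2}+\varepsilon+\varepsilon^{-1}\sup|H[P]|\le\delta_1 .$$
*Then there is $v$ with $|v|\le1$ and $\Delta v=0$ in $W_1$, such that $E$ is $\sigma\varepsilon$-close to $P+\varepsilon v$ over $W_{1/2}$.*

*Proof.* It suffices to take a sequence of data with $\delta_1\to0$ and prove the conclusion along a subsequence. We omit the index. Let $\mathbf n=-\nu$ be the outer normal, let $X=\partial_x$, and let $\tilde E$ be $E$ in the coordinates $(s,w)$.

Call $\varphi\in C^\infty(\overline{W_1})$ *admissible* if $\varphi\ge2$ outside a compact subset of $W_1$. For such $\varphi$ put
$$\psi=P+\varepsilon\varphi,\qquad G(\varphi)=\tilde E\cap\{s>\varphi\}.$$
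Volumes of these sets refer to $ds\,dw=\varepsilon^{-1}dp$. Constants may depend on $\varphi$, but are uniform along the sequence and under adding a constant in $[0,1]$ to $\varphi$.

*Step 1: truncation estimates.* Let $\chi=\Gamma(s-\varphi)$, where $\Gamma:\mathbb R\to[0,1]$ is smooth, nondecreasing and zero on $(-\infty,0]$. Far along the sequence, $\chi1_E$ has compact support in $C_1$. Comparing $1_E$ with $(1-\chi)1_E$ by (F1) gives
$$\int\chi\,d\mu\le\int_E|\nabla\chi|=\int_E\xi_\psi\cdot\nabla\chi=\int\chi\,\xi_\psi\cdot\mathbf n\,d\mu+\int_E\chi\,\mathcal H[\psi].$$
Let $\Gamma\uparrow1_{(0,\infty)}$ and use (5.1). With a uniform $o(1)$, we obtain
$$\frac1{2\varepsilon^2}\int_{\{s>\varphi\}}|\mathbf n-\xi_\psi|^2d\mu\le\int_{G(\varphi)}(\Delta\varphi+o(1))\le C|G(\varphi)|.\tag{5.2}$$

We have $X\cdot\xi_\psi=1/|\nabla(x-\psi)|\ge2c>0$ and $|\tilde Z_j\cdot\xi_\psi|\le C\varepsilon$. Therefore
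$$X\cdot\mathbf n\ge c-C|\mathbf n-\xi_\psi|^2,\qquad|\tilde Z_j\cdot\mathbf n|\le C(\varepsilon+|\mathbf n-\xi_\psi|).\tag{5.3}$$
Moreover, with $\mu$ transported to the new coordinates,
$$\tilde Z_j1_{\tilde E}=-\varepsilon^{-1}(\tilde Z_j\cdot\mathbf n)\,\mu,\qquad\int_{\tilde E}\Gamma'(s-\varphi)=\int\chi\,X\cdot\mathbf n\,d\mu.\tag{5.4}$$

Let $0<r\le1$, and choose $\Gamma=1$ on $[r,\infty)$ with $\Gamma'\le2/r$. Then (5.2)–(5.4) give
$$\mu(\{s>\varphi+r\})\le Cr^{-1}|G(\varphi)| .$$
For any $\Gamma$ we have $|\tilde Z_j\chi|\le C\Gamma'$, so the same formulas give
$$\mathcal V(\chi1_{\tilde E})\le C\mu(\{s>\varphi\})+C|G(\varphi)| .$$
Let $\Gamma\uparrow1_{(0,\infty)}$, apply this to $\varphi+r$, and use Lemma 5.1. We get
$$|G(\varphi+r)|^{1-\iota}\le C\,\mathcal V(1_{G(\varphi+r)})\le Cr^{-1}|G(\varphi)|.\tag{5.5}$$

*Step 2: compactness.* Given an open set $W'\Subset W_1$, choose an admissible $\varphi$ with $\varphi\le-3$ on $W'$. By (5.5), Lemma 5.1 and the Riesz–Kolmogorov theorem, $1_{\tilde E}$ subconverges in $L^1_{\rm loc}(\mathbb R\times W_1)$.

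By (5.2)–(5.4), the positive part of $\partial_s1_{\tilde E}$ has mass $O(\varepsilon^2)$ over $W'$. So the limit is a subgraph $\{s<v(w)\}$, with $|v|\le1$.

For $\eta\in C_c^\infty(W')$ we have $\int\eta^2X\cdot\mathbf n\,d\mu=\int\eta^2dw$. Hence $\limsup\int\eta^2d\mu\le C\int\eta^2dw$. Also $\mu(\mathbb R\times W')\le C$ by Step 1. For $j\ge2$, formulas (5.2)–(5.4) and Cauchy–Schwarz now give
$$\Big|\int v\,L_j\eta\Big|=\lim\varepsilon^{-1}\Big|\int\eta\,\tilde Z_j\cdot\mathbf n\,d\mu\Big|\le C\|\eta\|_{L^2}.$$
Thus $L_jv\in L^2_{\rm loc}$.

*Step 3: $\Delta v=0$.* The left side of (5.2) is nonnegative. In the limit, $\int(v-\varphi)_+\Delta\varphi\ge0$. That is,
$$\int\sum a_{ij}L_i(v-\varphi)_+\,L_j\varphi\le0\qquad\text{for all admissible }\varphi.\tag{5.6}$$

Fix $0\le\eta\in C_c^\infty(W_1)$ and $r>0$. Choose a smooth $\zeta\ge0$ that vanishes near $\operatorname{spt}\eta$ and equals $3$ outside a compact subset of $W_1$. Mollification in the group $\mathbb R\times\mathbb H^{n-1}$ gives smooth functions $v_k$ with $|v_k|\le1$, $v_k\to v$ and $L_jv_k\to L_jv$ in $L^2_{\rm loc}$.

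The functions $\varphi_k=v_k-r\eta+\zeta$ are admissible. The functions $(v-\varphi_k)_+$ are supported in a fixed compact set and converge to $r\eta$ in $L^2$. Their $L_j$-derivatives are bounded in $L^2$, so they converge weakly. Therefore (5.6) gives
$$\int\sum a_{ij}L_i\eta\,L_j(v-r\eta)\le0 .$$
Letting $r\to0$ yields $\Delta v\ge0$. The same argument for the complement of $E$, with $s$ replaced by $-s$, yields $\Delta v\le0$.

*Step 4: uniform convergence.* Now $v$ is smooth. Choose an admissible $\varphi\ge v$ with $\varphi=v$ on $W_{1/2}$. Then $|G(\varphi)|\to0$.

We may assume $\sigma\le1$. Put $I_j=|G(\varphi+\sigma(1-2^{-j}))|$. By (5.5),
$$I_{j+1}\le(C\sigma^{-1}2^jI_j)^{1/(1-\iota)} .$$
Once $I_0$ is small enough, this superlinear recursion forces $I_j\to0$. Hence $|G(\varphi+\sigma)|=0$ far along the sequence. This is the required upper inclusion. The lower one follows by considering the complement. ∎

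Fix $N\ge2$. Let $\mathcal P_N$ be the space of polynomials in $w$ that vanish at $0$ and have weighted degree at most $N$, where $t$ has weight $2$. Let $\|P\|$ be the sum of the absolute values of the coefficients. For $0<\theta<1$ put
$$E^\theta=\delta_{1/\theta}E,\qquad A^\theta=A\circ\delta_\theta,\qquad P^\theta=\theta^{-1}P\circ\delta_\theta .$$
Then $E^\theta$ is a minimizer for $A^\theta$, and $\|P^\theta\|\le\|P\|$. The operator $H^\theta$ associated with $A^\theta$ satisfies $H^\theta[P^\theta]=\theta\,H[P]\circ\delta_\theta$.

**Lemma 5.3 (improvement of flatness).** *There are $\theta,\lambda,\delta\in(0,\frac12)$ with $2\delta<\theta$, and a constant $C$, such that the following holds. Let $E$ be a minimizer in $C_1$ with $0\in\partial E$. Suppose that $E$ is $\varepsilon$-close to $P\in\mathcal P_N$ over $W_1$, and that*
$$\|A-A^0\|_{C^{N+2}},\ \|P\|,\ \varepsilon\le\delta,\qquad\|H[P]\|_{C^N}\le\lambda\varepsilon .$$
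*Put $\varepsilon'=\theta^{N-1/2}\varepsilon$. Then there is $P_*\in\mathcal P_N$ with $\|P_*-P\|\le C\varepsilon$, such that $E^\theta$ is $\varepsilon'$-close to $P_*^\theta$ over $W_1$ and $\|H^\theta[P_*^\theta]\|_{C^N}\le\lambda\varepsilon'$.*

*Proof.* Constants here do not depend on $\theta,\lambda,\delta$. If $\lambda$ and $\delta$ are small in terms of $\theta$, Proposition 5.2 applies with $\sigma=\theta^{N+1}$. Since $0\in\partial E$, the resulting $v$ satisfies $|v(0)|\le\theta^{N+1}$.

Let $q\in\mathcal P_N$ be the weighted Taylor polynomial of $v-v(0)$. Then $\|q\|\le C$ and $|v-q|\le C\theta^{N+1}$ on $W_\theta$. Also $\Delta q=0$, because $\Delta$ is homogeneous.

Let $R$ be the Taylor polynomial of $H[P]$ of weighted degree $N-2$. The operator $\Delta-a_{22}\partial_y^2$ lowers the weighted degree in $(z,t)$. So repeated integration in $y$ produces $q'\in\mathcal P_N$ with $\varepsilon\Delta q'=-R$ and $\|q'\|\le C\lambda$.

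Set $P_*=P+\varepsilon(q+q')$. Then $E^\theta$ is $C(\theta^N+\lambda)\varepsilon$-close to $P_*^\theta$. By (5.1),
$$H[P_*]=H[P]-R+O(\delta\varepsilon)\quad\text{in }C^N .$$
Taylor's theorem gives $\|(H[P]-R)\circ\delta_\theta\|_{C^N}\le C\theta^{N-1}\lambda\varepsilon$. Hence
$$\|H^\theta[P_*^\theta]\|_{C^N}\le C(\theta^N\lambda+\delta)\varepsilon .$$
Choose $\theta$ small, then $\lambda\le\theta^N$ small, and then $\delta\le\lambda\theta^N$ small. ∎

**Theorem 5.4.** *For each $k\ge1$ there is $\varepsilon_*>0$ such that the following holds. Let $E$ be a minimizer in $C_3$, with $\|A-A^0\|_{C^{2k+2}(C_3)}\le\varepsilon_*$ and*
$$\{x<-\varepsilon_*\}\subset E\subset\{x<\varepsilon_*\}\quad\text{in }C_3 .$$
*Then $E\cap C_1=\{x<u(w)\}$ for a function $u$ of Euclidean class $C^{k,1/4}_{\rm loc}(W_1)$.*

*Proof.* Let $N=2k$ and $p\in\partial E\cap C_1$. The set $p^{-1}E$ is a minimizer in $C_1$ for $A(p\,\cdot)$, and for this matrix field $\|H[0]\|_{C^N}\le C\varepsilon_*$. So Lemma 5.3 applies with $P_0=0$ and $\varepsilon_0=C\varepsilon_*/\lambda$.

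Iterate it, with $\varepsilon_j=\theta^{j(N-1/2)}\varepsilon_0$. We have $\|P_{j+1}\|\le\|P_j\|+C\varepsilon_j$, so the hypotheses persist if $\varepsilon_*$ is small.

At the original scale, step $j$ changes the coefficients of weighted degree $i$ by at most $C\theta^{j(N+1/2-i)}$. These polynomials therefore converge to some $P_p\in\mathcal P_N$, bounded uniformly in $p$. Since $2\delta<\theta$, induction shows that boundary points in $C_1$ with $\|w\|<\theta^j$ lie in $C_{\theta^j}$. Summing the errors gives
$$|x-P_p(w)|\le C\|w\|^{N+1/2}\qquad\text{on }\partial(p^{-1}E)\cap C_1 .$$

The $w$-component of $p^{-1}q$ is $\Lambda_p(w_q-w_p)$, where $\Lambda_p$ is a linear map bounded uniformly in $p$. Also $\|w\|\le C|w|^{1/2}$ on bounded sets. Hence, for $p,q\in\partial E\cap C_1$ with $|w_q-w_p|$ small,
$$\big|x_q-x_p-P_p(\Lambda_p(w_q-w_p))\big|\le C|w_q-w_p|^{k+1/4}.$$

Each segment $\{w=\mathrm{const}\}$ meets $\partial E$, because $1_E$ is locally constant off $\partial E$. By the last estimate, it does so exactly once. The resulting function $u$ has polynomial approximations of order $k+\frac14$ at every point, with uniform constants. Campanato's characterization of Hölder spaces gives $u\in C^{k,1/4}_{\rm loc}$. ∎

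## 6. Proof of Theorem A

Let $\Sigma$ be the set of points of $\partial E$ near which $\partial E$ is not a smooth noncharacteristic hypersurface. It is relatively closed.

**Lemma 6.1.** *For each compact $\mathcal K\subset\Sigma$ there is $c>0$ such that*
$$\int_{B_r(p)}|\nu-v|^2d\mu\ge c\,r^{Q-1}\qquad\text{for all }p\in\mathcal K,\ r<c,\ v\in\mathbb R^{2n}.$$

*Proof.* Otherwise there are $p_j\to p$ in $\mathcal K$, $r_j\to0$ and $v_j$ such that the sets $E_j=\delta_{1/r_j}(p_j^{-1}E)$ satisfy $\int_{B_1}|\nu_j-v_j|^2d\mu_j\to0$. Their matrix fields converge smoothly to $A^0=A(p)$.

By (F1) and (F2), we may assume that $v_j\to v$ with $|v|=1$, and that $E_j\to E_\infty$ in $L^1_{\rm loc}$. In $B_1$, the derivative $D_H1_{E_\infty}$ is a nonnegative measure times the constant vector $(A^0)^{-1}v$.

The unitary group acts on $\mathbb H^n$ by volume-preserving automorphisms that commute with dilations, and it is transitive on horizontal directions. After such a change of coordinates, we may assume that $Z_11_{E_\infty}\le0$ and $Z_i1_{E_\infty}=0$ for $i\ge2$. Then $T=[Z_3,Z_4]$ and $\partial_y$ also annihilate $1_{E_\infty}$.

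By (F2), it follows that $E_\infty=\{x<0\}$ near the origin, and that the boundaries $\partial E_j$ converge uniformly to $\{x=0\}$ there. After a fixed dilation, Theorem 5.4 with $k=1$ applies for large $j$. So $\partial E$ is a noncharacteristic $C^1$ hypersurface near $p_j$.

At each point of this hypersurface, the blow-ups of $E$ converge to a vertical half-space. So Theorem 5.4 applies there for every $k$, at a scale depending on $k$. The hypersurface is therefore smooth, which contradicts $p_j\in\Sigma$. ∎

At a point of the reduced boundary, the averages of $\nu$ over $B_r$ tend to a unit vector $v$. Hence $\int_{B_r}|\nu-v|^2d\mu=o(r^{Q-1})$, and the point is not in $\Sigma$.

It remains to prove the covering bound. Let $\mathcal K\subset\Sigma$ be compact, and choose $U$ with $\mathcal K\subset U\Subset\Omega$. For small $h$, take a maximal disjoint family of balls $B_h(p_1),\dots,B_h(p_M)$ centered in $\mathcal K$. Let $O_i$ be the Euclidean ball of radius $h$ about $p_i$.

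For $p\in O_i$ and $q\in B_h(p_i)$, we have $|p-q|+|pq^{-1}|\le Ch$. In the notation of (2.2), this gives
$$k(p,q)\ge ch^{-2n-1},\qquad|v(p,q)-\nu(q)|\le Ch .$$
The sets $O_i\times B_h(p_i)$ are disjoint. By Lemma 2.1(b), formula (2.2), and Lemma 6.1 applied with the vector $\bar\nu(p)$,
$$Ch^2\ge\int_Ume\ \ge\ \sum_{i=1}^M ch^{-2n-1}\int_{O_i}\int_{B_h(p_i)}|v(p,q)-\bar\nu(p)|^2\,d\mu(q)\,dp\ \ge\ cMh^{Q-1}.$$
Thus $M\le Ch^{3-Q}$, and the balls $B_{2h}(p_i)$ cover $\mathcal K$. ∎
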